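\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem*{des}{Description of the randomisation}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Observability from Delone sets]{Observability from Delone sets via Galilean randomisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the union of the balls of a fixed radius around the points of a Delone set in $\RR^d$. We prove that the Schr\"odinger equation is observable from $S$ in every time $T>0$ and every dimension, for the free Laplacian and for every continuous periodic potential. The set $S$ need not be periodic, and it need not satisfy a geometric control condition. For the free Laplacian, the cost has the optimal order $e^{C/T}$, and the scale-free unique continuation principle holds on every energy interval with a constant that does not depend on the position of the interval. The proof averages over Galilean frames, which reduces all energies to unique continuation at the bottom of the spectrum. As applications we obtain a uniform lifting of all eigenvalues by a Delone potential and polynomial energy decay for waves with non-periodic damping. Finally, for $d\ge3$ we construct a smooth, bounded, real potential for which observability and energy-independent unique continuation both fail.
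\end{abstract}

\maketitle

\section{Introduction}

Suppose that a quantum particle can be detected only inside small balls which are spread through space. At low energies, quantitative unique continuation guarantees that a definite part of its wave function lies in the balls, however they are arranged. At high energies the particle moves along straight lines, and these may avoid all the balls. Whether it is detected nevertheless is a basic question in the control theory of the Schr\"odinger equation. In more than one dimension, the known positive answers rely on periodicity or on some other special structure of the array. This article gives an answer for arbitrary Delone sets.

We write $\Lambda_L(x)$ for the open cube in $\RR^d$ with centre $x$ and side $L$, and $\Lambda_L:=\Lambda_L(0)$. The norm of $\mathrm L^2(\RR^d)$ is $\norm{\cdot}$, and that of $\mathrm L^2(S)$ is $\norm{\cdot}_S$.

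\begin{defn}
A set $D\subseteq\RR^d$ is \emph{$R$-dense} if it meets $\Lambda_R(x)$ for every $x\in\RR^d$. A \emph{Delone set} is a uniformly discrete set which is $R$-dense for some $R$. For $\delta>0$ we put
\[
 S_\delta(D):=\{x\in\RR^d:\dist(x,D)<\delta\}.
\]
\end{defn}

Uniform discreteness will play no role in the proofs.

\begin{defn}
Let $V$ be bounded and real. The operator $H=-\Delta+V$ is \emph{observable from $S\subseteq\RR^d$ in time $T>0$} if there is a constant $C$, the \emph{cost}, such that
\begin{equation}\label{obs}
 \norm f^2\le \frac CT\int_0^T\norm{e^{-itH}f}_S^2\,dt
 \qquad\text{for all } f\in \mathrm L^2(\RR^d).
\end{equation}
\end{defn}

By duality, \eqref{obs} means that every state can be steered to every other state by a source supported in $[0,T]\times S$. If $D$ is not $R$-dense for any $R$, then $-\Delta$ is not observable from $S_\delta(D)$, as one sees by translating a fixed state into larger and larger holes. The problem is the converse. Three groups of results bear on it.

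\begin{enumerate}
\item \emph{Periodic sets.} On a flat torus, $-\Delta$ is observable from every non-empty open set by the work of Jaffard \cite{J} and Komornik \cite{Ko}. Anantharaman and Maci\`a \cite{AM} included continuous potentials. Floquet theory carries such results over to periodic subsets of $\RR^d$, see Wunsch \cite{Wu} and T\"aufer \cite{T}. For measurable periodic sets we refer to \cite{LM,BZ}.
\item \emph{Non-periodic sets.} For $d=1$, observability of $-\Delta$ in some time is equivalent to thickness of $S$ \cite{HWW,MP}. For $d\ge2$ it holds if every sufficiently long line segment spends a fixed proportion of its length well inside $S$ \cite{BJ,GJM}. This geometric control condition already fails for small balls around $\ZZ^d$. A weaker geometric condition, which covers periodic open sets, is studied in \cite{GK}.
\item \emph{Unique continuation.} The scale-free unique continuation principle of Rojas-Molina and Veseli\'c \cite{RMV}, extended to spectral subspaces in \cite{NTTV}, holds for every Delone set and every bounded potential. At energy $E$ it gives $\norm f_S\ge e^{-C(1+\sqrt E)}\norm f$. This is enough to control the heat equation, but not the Schr\"odinger equation. Whether the constant can be made to depend only on the length of the energy interval is discussed in \cite{EV}.
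\end{enumerate}

The results in (i) are uniform in the energy but need periodicity, while those in (iii) need no periodicity but deteriorate with the energy. To our knowledge, observability from $S_\delta(D)$ for a general Delone set has been open in every dimension $d\ge2$, even for $V=0$ and large $T$.

We use the tool with which M\"uller and Rojas-Molina \cite{MRM} removed periodicity from the initial length-scale estimate for Bernoulli potentials. In every large cube they select one site whose random coupling is switched on. Unique continuation then lifts the bottom of the spectrum, wherever the selected sites lie. We make a similar selection, with time in place of the random configuration. In a moving frame, the Delone set sweeps through each cube, and we select a small subcube which is covered for a fixed fraction of the time. The resulting low-energy estimate does not depend on the velocity of the frame. We may therefore randomise the velocity, and so bring every part of the wave function to the bottom of the spectrum.

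Section~\ref{s:moving} contains the low-energy estimate. In Section~\ref{s:obs} we prove that $-\Delta$ is observable from $S_\delta(D)$ for every Delone set and every $T>0$, with cost $e^{C(1+1/T)}$. We also prove unique continuation on energy intervals of length $w$ with constant $e^{C(1+\sqrt w)}$, uniformly in the position of the interval. This is Theorem~\ref{t:free}. Theorem~\ref{t:per} extends observability to continuous periodic potentials.

Section~\ref{s:appl} gives applications to eigenvalue lifting and damped waves. In Section~\ref{s:counter} we show that, in contrast to \cite{MRM}, the background potential cannot be arbitrary. For $d\ge3$, Theorem~\ref{t:counter} provides a smooth bounded potential for which the factor $e^{-C\sqrt E}$ in (iii) is sharp on arbitrarily short energy intervals. A gluing lemma for this construction is proved in Appendix~\ref{a:glue}.

We do not treat general measurable thick sets or large discontinuous periodic potentials. The case of large non-periodic potentials in $d=2$ also remains open.

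\section{Unique continuation from a moving Delone set}\label{s:moving}

We write $P:=-i\nabla$, and $\chi_I(A)$ for the spectral projections of a self-adjoint operator $A$. Positive constants $c_d,C_d$ depend only on the dimension and may change from line to line. We recall the scale-free unique continuation principle in the form we need.

\begin{thm}[\cite{NTTV}]\label{t:ucp}
There is $N_d>0$ with the following property. Let $0<\varrho<1/2$, and let $\Omega\subseteq\RR^d$ be a measurable set which contains, for every $j\in\ZZ^d$, a ball of radius $\varrho$ lying in $\Lambda_1(j)$. Let $W$ be bounded and real, and let $\mu\ge0$. Then
\[
 \norm f_\Omega^2\ge\varrho^{N_d(1+\norm W_\infty^{2/3}+\mu)}\norm f^2
 \qquad\text{for all } f\in\ran\chi_{(-\infty,\mu^2]}(-\Delta+W).
\]
\end{thm}

Conjugation with $e^{i\xi\cdot x}$ shows that the same estimate holds for $|P-\xi|^2+W$, for every $\xi\in\RR^d$. The essential feature of the next lemma is that its constants depend neither on $\xi$ nor on the velocity $\eta$.

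\begin{lem}\label{l:moving}
Let $D$ be $1$-dense, $\delta\in(0,1]$, $T>0$ and $\xi,\eta\in\RR^d$. Let $W\ge0$ be bounded and $A_0:=|P-\xi|^2+W$. Let $A:=A_0+B$, where $B\ge0$ is a bounded operator commuting with $A_0$. Then, for all $g\in\mathrm L^2(\RR^d)$,
\begin{equation}\label{moving}
 \norm{e^{-TA}g}^2\le K\bigg(\frac1T\int_0^T\norm{e^{-itA}g}^2_{S_\delta(D)+t\eta}\,dt\bigg)^{\theta}\norm g^{2-2\theta}.
\end{equation}
Here $\theta$ depends only on $d$ and $\delta$, and
\begin{equation}\label{const}
 c_d\delta^d\le\theta\le\tfrac12,\qquad
 K=\exp\Big(C_d\log^2(2/\delta)\big(1+\norm W_\infty^{2/3}+1/T\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
Denote the expression in brackets in \eqref{moving} by $\mathcal O$.

\emph{Step 1: selection.} Put $n:=\lceil\sqrt d/\delta\rceil+1$, and divide the closure of each $\Lambda_1(j)$, $j\in\ZZ^d$, into $n^d$ closed subcubes. Their diameter is less than $\delta$. At each time $t$, one of them contains a point of $D+t\eta$ and is therefore contained in $S_\delta(D)+t\eta$. Hence there are a subcube $Q_j$ and a measurable set $I_j\subseteq[0,T]$ with
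\begin{equation}\label{select}
 |I_j|\ge Tn^{-d},\qquad Q_j\subseteq S_\delta(D)+t\eta\quad\text{for } t\in I_j.
\end{equation}
The set $\Omega:=\bigcup_jQ_j$ satisfies the hypothesis of Theorem~\ref{t:ucp} with $\varrho=1/(3n)$.

\emph{Step 2: from real to imaginary time.} We claim that, with $\vartheta:=n^{-d}/(2\pi)$,
\begin{equation}\label{twoconst}
 \norm{e^{-TA}g}_\Omega^2\le2\,\mathcal O^{\vartheta}\norm g^{2-2\vartheta}.
\end{equation}
This step uses only that $A\ge0$. Replacing $A$ by $\min\{\lfloor\nu A\rfloor/\nu,\nu\}$ and letting $\nu\to\infty$ afterwards, we may assume that $A$ has finite spectrum. For almost every $x$, the function $F_x(z):=(e^{-izA}g)(x)$ is then an exponential sum which is bounded in the lower half-plane. Thus
\[
 \log|F_x(-iT)|^2\le\int_\RR\log|F_x(t)|^2\,p(dt),\qquad p(dt):=\frac{T\,dt}{\pi(T^2+t^2)}.
\]
On $[0,T]$ the density of the probability measure $p$ lies between $1/(2\pi T)$ and $1/T$. So $I_j$ has a subset of $p$-measure exactly $\vartheta$. We apply Jensen's inequality on this subset and on its complement. Since $\vartheta^{-\vartheta}(1-\vartheta)^{\vartheta-1}\le2$, we get
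\[
 |F_x(-iT)|^2\le2\bigg(\frac1T\int_{I_j}|F_x(t)|^2dt\bigg)^{\vartheta}
 \bigg(\int_\RR|F_x(t)|^2p(dt)\bigg)^{1-\vartheta}.
\]
Now integrate over $x\in Q_j$ and sum over $j$. H\"older's inequality, \eqref{select} and the unitarity of $e^{-itA}$ give \eqref{twoconst}.

\emph{Step 3: unique continuation.} We use the standard passage from a spectral inequality to an interpolation inequality, see e.g.\ \cite{WWZZ}. Let $f:=e^{-TA}g=e^{-TA_0}e^{-TB}g$. For every $\mu\ge0$ we have $\norm{\chi_{(\mu^2,\infty)}(A_0)f}\le e^{-T\mu^2}\norm g$. Put $\kappa:=\frac12N_d\log(3n)$ and $\kappa_0:=\kappa(1+\norm W_\infty^{2/3})$. Theorem~\ref{t:ucp}, applied to $\chi_{[0,\mu^2]}(A_0)f$, yields
\begin{align*}
 \norm f&\le2e^{\kappa_0+\kappa\mu}\big(\norm f_\Omega+e^{-T\mu^2}\norm g\big)\\
 &\le2e^{\kappa_0+\kappa^2/(2T)}\big(e^{T\mu^2/2}\norm f_\Omega+e^{-T\mu^2/2}\norm g\big).
\end{align*}
Choose $\mu$ with $e^{T\mu^2}=\norm g/\norm f_\Omega\ge1$, or let $\mu\to\infty$ if $\norm f_\Omega=0$. Then
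\[
 \norm f^2\le16\,e^{2\kappa_0+\kappa^2/T}\norm f_\Omega\norm g .
\]
Together with \eqref{twoconst}, this proves the lemma with $\theta:=\vartheta/2$.
\end{proof}

\section{Observability at all energies}\label{s:obs}

The main results of this paper are the following two theorems.

\begin{thm}\label{t:free}
Let $d\ge1$ and $0<\delta\le R$, and let $D\subseteq\RR^d$ be $R$-dense. Put $S:=S_\delta(D)$ and $\mathcal K:=C_d(R/\delta)^d\log^2(2R/\delta)$.
\begin{enumerate}
\item For all $T>0$ and $f\in\mathrm L^2(\RR^d)$,
\[
 \norm f^2\le e^{\mathcal K(1+R^2/T)}\,\frac1T\int_0^T\norm{e^{it\Delta}f}_S^2\,dt .
\]
\item For all $E\in\RR$, $w>0$ and $f\in\ran\chi_{[E-w,E]}(-\Delta)$,
\[
 \norm f^2\le e^{\mathcal K(1+R\sqrt w)}\norm f_S^2 .
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{t:per}
Let $V$ be real, continuous and periodic with respect to a lattice in $\RR^d$, and let $R,\delta,T>0$. Then $-\Delta+V$ is observable from $S_\delta(D)$ in time $T$ for every $R$-dense set $D$. The cost depends only on $V$, $R$, $\delta$ and $T$.
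\end{thm}

\begin{rems}
\leavevmode
\begin{enumerate}
\item The dependence on $T$ and $w$ in Theorem~\ref{t:free} is optimal whenever $S$ misses a ball, say around the origin. Indeed, $f(x)=e^{-|x|^2/(4T)}$ satisfies $|e^{it\Delta}f(x)|^2\le e^{-|x|^2/(4T)}$ for $0\le t\le T$. So the cost is at least $e^{c/T}$ for small $T$; compare \cite{Mi}. For part (ii), take $T=w^{-1/2}$ and project the same $f$ onto the energies in $[0,w]$.
\item Theorem~\ref{t:free} holds with the same constants on every flat torus, provided the lift of $D$ is $R$-dense. To see this, apply it to $\zeta(x/L)f(x)$, where $f$ is a trigonometric polynomial and $\hat\zeta\in C_c^\infty$, and let $L\to\infty$. Thus the results of \cite{J,Ko} follow, with an explicit cost and without any information on lattice points.
\item Step 2 in the proof of Lemma~\ref{l:moving} is the classical two-constants theorem. For uniqueness from sets of positive measure in the context of observability on tori, see \cite{BZ}.
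\end{enumerate}
\end{rems}

\begin{des}
Let $Y\subseteq\RR^d$ be a subspace of dimension $k$, and let $P_Y$ be the component of $P$ in $Y$. Let $\phi$ be the indicator function of the ball of radius $\delta/2$ in $Y$, normalised in $\mathrm L^2(Y)$. For $\xi\in Y$ define
\[
 \Phi_\xi f(x):=\int_Y\phi(y)e^{i\xi\cdot y}f(x-y)\,dy .
\]
This operator is a function of $P_Y-\xi$. It selects the momenta near $\xi$, and it moves supports by at most $\delta/2$. We denote by $d\xi$ the Lebesgue measure on $Y$ divided by $(2\pi)^k$. For $k=0$ we put $\Phi_0:=1$ and omit the integration.

Plancherel's theorem gives $\int|\Phi_\xi f(x)|^2d\xi=\int_Y\phi(y)^2|f(x-y)|^2dy$. Consequently,
\begin{equation}\label{planch}
 \int\norm{\Phi_\xi f}^2d\xi=\norm f^2,\qquad
 \int\norm{\Phi_\xi f}_{S_{\delta/2}(D)}^2\,d\xi\le\norm f^2_{S_\delta(D)} .
\end{equation}
So for normalised $f$ we may regard $\xi$ as a random momentum with law $\norm{\Phi_\xi f}^2d\xi$. In the frame moving with velocity $2\xi$, a fixed part of $\Phi_\xi f$ has low energy on average. More precisely, Fourier transformation in $Y$ shows that
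\begin{equation}\label{gain}
 \int\norm{e^{-T|P_Y-\xi|^2}\Phi_\xi f}^2d\xi=q\norm f^2,\qquad
 q:=\norm{e^{T\Delta_Y}\phi}^2_{\mathrm L^2(Y)} .
\end{equation}
The explicit heat kernel gives
\begin{equation}\label{q}
 q\ge\Big(\int_Y\phi\Big)^2(8\pi T)^{-k/2}e^{-\delta^2/(8T)}\ge c_d\delta^de^{-1/T}
 \qquad\text{for }\delta,T\in(0,1].
\end{equation}
\end{des}

\begin{lem}\label{l:boost}
Let $D$ be $1$-dense and $\delta,T\in(0,1]$. Let $\RR^d=X\oplus Y$ be an orthogonal decomposition, and let $W\ge0$ be bounded and invariant under translations in $Y$. Put $H_0:=-\Delta+W$ and $h:=|P_X|^2+W$. Then, for all $f\in\mathrm L^2(\RR^d)$,
\[
 \norm{e^{-Th}f}^2\le K\bigg(\frac1T\int_0^T\norm{e^{-itH_0}f}^2_{S_\delta(D)}\,dt\bigg)^\theta\norm f^{2-2\theta},
\]
where $\theta$ and $K$ have the form \eqref{const}.
\end{lem}

\begin{proof}
Functions of $P_Y$ commute with $h$ and $H_0$. For $\xi\in Y$ let
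\[
 A_\xi:=|P-\xi|^2+W=h+|P_Y-\xi|^2=H_0-2\xi\cdot P+|\xi|^2 .
\]
Then $|(e^{-itA_\xi}g)(x)|=|(e^{-itH_0}g)(x+2t\xi)|$ for every $g$. We apply Lemma~\ref{l:moving} with radius $\delta/2$, velocity $\eta=-2\xi$, $B=0$ and $g=\Phi_\xi f$. It gives
\[
 \norm{e^{-T|P_Y-\xi|^2}\Phi_\xi e^{-Th}f}^2
 \le K\bigg(\frac1T\int_0^T\norm{\Phi_\xi e^{-itH_0}f}^2_{S_{\delta/2}(D)}\,dt\bigg)^\theta\norm{\Phi_\xi f}^{2-2\theta}.
\]
Integrate over $\xi$. On the left use \eqref{gain}, and on the right use H\"older's inequality and \eqref{planch}. By \eqref{q}, the factor $1/q$ can be absorbed into $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
By scaling we may assume that $R=1$.

\emph{Part} (i). For $T\le1$ apply Lemma~\ref{l:boost} with $Y=\RR^d$ and $W=0$. Then $h=0$, so \eqref{obs} holds with cost $K^{1/\theta}$. By \eqref{const} this has the asserted form. For $T>1$, divide $[0,T]$ into intervals of equal length between $1/2$ and $1$, and average the corresponding estimates.

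\emph{Part} (ii). Take $Y=\RR^d$ and $T:=1/(1+\sqrt w)$. Put
\[
 B:=(E-|P|^2)\,\chi_{[E-w,E]}(|P|^2),\qquad A_\xi:=|P-\xi|^2+B,
\]
so that $0\le B\le w$. The function $g:=\Phi_\xi f$ lies in the range of $\chi_{[E-w,E]}(|P|^2)$. On this range, $A_\xi=E+|\xi|^2-2\xi\cdot P$. Hence $|(e^{-itA_\xi}g)(x)|=|g(x+2t\xi)|$, and Lemma~\ref{l:moving} with $\eta=-2\xi$ gives
\[
 e^{-2Tw}\norm{e^{-T|P-\xi|^2}\Phi_\xi f}^2\le\norm{e^{-TA_\xi}\Phi_\xi f}^2
 \le K\norm{\Phi_\xi f}_{S_{\delta/2}(D)}^{2\theta}\norm{\Phi_\xi f}^{2-2\theta}.
\]
Integrating over $\xi$ as before, we obtain $\norm f^2\le(Ke^{2Tw}/q)^{1/\theta}\norm f_S^2$. Since $Tw\le\sqrt w$ and $1/T=1+\sqrt w$, the claim follows from \eqref{const} and \eqref{q}.
\end{proof}

For a periodic potential we combine Lemma~\ref{l:boost} with a decomposition of momentum space according to resonances. This kind of decomposition, together with the averaging of the potential, is taken from \cite{AM}.

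\begin{proof}[Proof of Theorem~\ref{t:per}]
We may assume that $R=1$, $\delta,T\le1$ and $V\ge0$. Let $H:=-\Delta+V$, and let $\Gamma^*$ be the dual of the period lattice. Suppose that the claim fails. Then there are normalised $f_n$ and $1$-dense sets $D_n$ with
\begin{equation}\label{contra}
 \lim_{n\to\infty}\int_0^T\norm{e^{-itH}f_n}^2_{S_\delta(D_n)}\,dt=0 .
\end{equation}

\emph{Step 1: choice of a subspace.} Only countably many subspaces $X$ are spanned by vectors of $\Gamma^*$. After passing to a subsequence, the limits
\[
 a(X,M):=\lim_{n\to\infty}\norm{\chi_{[0,M]}(|P_X|)f_n}
\]
exist for all these $X$ and all $M\in\NN$. We have $a(\{0\},M)=1$. Fix an $X$ of maximal dimension such that $a(X,M_0)=:2a_0>0$ for some $M_0$, and put $Y:=X^\perp$.

Let $W\ge0$ be the mean of $V$ over translations in $Y$. Its Fourier series consists of the terms of $V$ with frequency in $X$. Define $H_0$ and $h$ as in Lemma~\ref{l:boost}. Choose $\zeta\in C_c^\infty(X)$ with $0\le\zeta\le1$ and $\zeta=1$ on the unit ball. For $M\ge M_0$ put
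\[
 \Pi:=\zeta(P_X/M),\qquad g_n:=\Pi f_n,\qquad v_n(t):=e^{-itH_0}g_n .
\]
If $m\in\Gamma^*\setminus X$, then bounds on $P_X$ and on $m\cdot P_Y$ together bound $P_{X+\RR m}$. So the maximality of $X$ implies
\begin{equation}\label{nonres}
 \lim_{n\to\infty}\norm{\chi_{[0,M']}(|m\cdot P_Y|)g_n}=0\qquad\text{for every }M'>0 .
\end{equation}

\emph{Step 2: averaging the potential.} We claim that, for fixed $M$,
\begin{equation}\label{aver}
 \lim_{n\to\infty}\ \sup_{0\le t\le T}\norm{e^{-itH}g_n-v_n(t)}=0 .
\end{equation}
By Fej\'er's theorem, $V-W$ is a uniform limit of trigonometric polynomials with frequencies in $\Gamma^*\setminus X$. By Duhamel's formula, it therefore suffices to show that $\int_0^te^{isH}e^{im\cdot x}v_n(s)\,ds\to0$, uniformly in $t$, for each $m\in\Gamma^*\setminus X$.

Let $\Theta:=\chi_{(M',\infty)}(|m\cdot P_Y|)$ and $b:=(2m\cdot P_Y)^{-1}\Theta$, so that $\norm b\le1/M'$. Both operators commute with $H_0$ and $P_X$. Hence
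\[
 He^{im\cdot x}b-e^{im\cdot x}bH_0=e^{im\cdot x}\Theta+e^{im\cdot x}\big(2m\cdot P_X+|m|^2+V-W\big)b .
\]
Moreover, $\norm{|P_X|v_n(s)}^2\le\langle g_n,hg_n\rangle$ is bounded uniformly in $n$ and $s$. Integrating the derivative of $e^{isH}e^{im\cdot x}b\,v_n(s)$, we find
\[
 \bigg\Vert\int_0^te^{isH}e^{im\cdot x}v_n(s)\,ds\bigg\Vert\le\frac{C}{M'}+T\norm{(1-\Theta)g_n},
\]
with $C$ independent of $n$, $t$ and $M'$. (The differentiation is justified if $P_Y$ is bounded on $g_n$, and the general case follows by truncation.) Let $n\to\infty$, using \eqref{nonres}, and then let $M'\to\infty$. This proves \eqref{aver}.

\emph{Step 3: the contradiction.} Choose functions $a_n$ with values in $[0,1]$ and Lipschitz constant $2/\delta$, equal to $1$ on $S_{\delta/2}(D_n)$ and to $0$ outside $S_\delta(D_n)$. The operator $\Pi$ is a convolution along $X$ with an integrable kernel at scale $1/M$. Since $V$ and the $a_n$ are equicontinuous,
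\[
 \varepsilon(M):=\norm{[\Pi,V]}+\sup_n\norm{[\Pi,a_n]}\longrightarrow0\qquad\text{as }M\to\infty .
\]
As $\Pi$ commutes with $\Delta$, we have $\norm{[\Pi,e^{-itH}]}\le\norm{[\Pi,V]}$ for $0\le t\le1$. Thus
\[
 \norm{a_ne^{-itH}g_n}\le\norm{a_ne^{-itH}f_n}+\varepsilon(M).
\]
Now \eqref{contra}, \eqref{aver} and Lemma~\ref{l:boost} with radius $\delta/2$ give
\begin{equation}\label{upper}
 \limsup_{n\to\infty}\norm{e^{-Th}g_n}^2\le K\varepsilon(M)^{2\theta},
\end{equation}
where $K$ and $\theta$ do not depend on $M$.

On the other hand, let $g_n^0:=\chi_{[0,M_0]}(|P_X|)f_n$. For large $n$ we have $\langle g_n^0,g_n\rangle=\norm{g_n^0}^2\ge a_0^2$. Also $\langle g_n^0,hg_n^0\rangle\le M_0^2+\norm V_\infty$. With $\mu:=4a_0^{-4}(M_0^2+\norm V_\infty)$ it follows that $\norm{\chi_{(\mu,\infty)}(h)g_n^0}\le a_0^2/2$, and hence that $\norm{\chi_{[0,\mu]}(h)g_n}\ge a_0^2/2$. Therefore $\norm{e^{-Th}g_n}\ge e^{-T\mu}a_0^2/2$. This bound is independent of $M$ and contradicts \eqref{upper} for large $M$.
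\end{proof}

\section{Applications}\label{s:appl}

Throughout this section, $D$ is $R$-dense, $0<\delta\le R$ and $S:=S_\delta(D)$.

\subsection{Lifting of all eigenvalues}

We first pass to a stationary estimate.

\begin{cor}\label{c:res}
Let $H=-\Delta+V$ with $V$ real, continuous and periodic. There is $C>0$, depending only on $d$, $V$, $R$ and $\delta$, such that
\begin{equation}\label{res}
 \norm f\le C\big(\norm f_S+\norm{(H-E)f}\big)\qquad\text{for all }E\in\RR,\ f\in\mathrm H^2(\RR^d).
\end{equation}
If $V'$ is real and $w+\norm{V'}_\infty\le1/(2C)$, then $\norm f\le2C\norm f_S$ for all $E\in\RR$ and all $f\in\ran\chi_{[E-w,E+w]}(H+V')$.
\end{cor}

\begin{proof}
Insert $\norm{e^{-it(H-E)}f-f}\le t\norm{(H-E)f}$ into \eqref{obs} with $T=1$. For the second statement, note that $\norm{(H-E)f}\le(w+\norm{V'}_\infty)\norm f$.
\end{proof}

The lifting used in \cite{MRM} concerns the lowest eigenvalue. For the Laplacian it holds uniformly throughout the spectrum. Let $-\Delta_L$ be the Dirichlet Laplacian on $\Lambda_L$, and let $\lambda_k(\cdot)$ denote the $k$th eigenvalue.

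\begin{cor}
Let $U\ge0$ be bounded, with $U\ge u_0>0$ on $S$. There is $c>0$, depending only on $d$, $R$, $\delta$ and $u_0$, such that
\[
 \lambda_k(-\Delta_L+U)\ge\lambda_k(-\Delta_L)+c\qquad\text{for all }L\ge R,\ k\in\NN .
\]
\end{cor}

\begin{proof}
Let $\psi$ be in the domain of $-\Delta_L$. Extend it to $\RR^d$ by odd reflections in the faces of $\Lambda_L$, and reflect $D\cap\Lambda_L$ in the same way. The resulting point set is $2R$-dense, and its $\delta$-neighbourhood meets $\Lambda_L$ in a subset of $S$. Apply \eqref{res} with $V=0$ to $\zeta(x/N)\psi(x)$, where $0\ne\zeta\in C_c^\infty(\RR^d)$, and let $N\to\infty$. This gives
\[
 \norm\psi_{\Lambda_L}\le C\big(\norm\psi_{S\cap\Lambda_L}+\norm{(-\Delta_L-E)\psi}_{\Lambda_L}\big).
\]
By the min-max principle we may assume that $U=u_0\chi_S$. If $\psi$ is a normalised eigenfunction of $-\Delta_L+sU$ with $s\in[0,1]$, it follows that $1\le C(1+u_0)\norm\psi_{S\cap\Lambda_L}$. So every analytic eigenvalue branch has $s$-derivative $\langle\psi,U\psi\rangle\ge u_0C^{-2}(1+u_0)^{-2}=:c$. Integrate over $s$.
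\end{proof}

\subsection{Damped waves}

Let $a\ge0$ be bounded, with $\inf_Sa>0$, and consider
\begin{equation}\label{kg}
 \partial_t^2v+a(x)\partial_tv-\Delta v+v=0 .
\end{equation}
For damping on such a set, Burq and Joly \cite{BJ} proved logarithmic decay of smooth solutions. Wunsch \cite{Wu} obtained the rate $t^{-1/2}$ for periodic damping. His rate holds without periodicity.

\begin{cor}
There is $C>0$ such that the solutions of \eqref{kg} satisfy
\[
 \norm{(v,\partial_tv)(t)}_{\mathrm H^1\times\mathrm L^2}\le C(1+t)^{-1/2}\norm{(v,\partial_tv)(0)}_{\mathrm H^2\times\mathrm H^1},\qquad t\ge0 .
\]
\end{cor}

\begin{proof}
Put $G:=(1-\Delta)^{1/2}$. The operator $\mathcal A(v_0,v_1):=(v_1,-G^2v_0-av_1)$ generates a contraction semigroup on $\mathrm H^1\times\mathrm L^2$. By the theorem of Borichev and Tomilov \cite{BT}, the claim follows if $i\RR$ lies in the resolvent set of $\mathcal A$ and $\norm{(i\lambda-\mathcal A)^{-1}}=O(\lambda^2)$ as $|\lambda|\to\infty$. Boundary points of the spectrum are approximate eigenvalues. It is therefore enough to prove that
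\begin{equation}\label{apriori}
 \norm{\mathbf v}\le C(1+|\lambda|)^2\norm F\qquad\text{if }(i\lambda-\mathcal A)\mathbf v=F .
\end{equation}
By complex conjugation we may assume that $\lambda\ge0$.

Write $\mathbf v=(v_0,v_1)$ and $z_\pm:=v_1\pm iGv_0$. Then
\[
 \norm{a^{1/2}v_1}^2=\operatorname{Re}\langle F,\mathbf v\rangle\le\norm F\norm{\mathbf v},\qquad
 \norm{(\lambda\mp G)z_\pm}\le Cr,
\]
where $r:=\norm F+\norm{a^{1/2}v_1}$. Hence $\norm{z_-}\le Cr$, and $\norm{z_+}_S=\norm{2v_1-z_-}_S\le Cr$. On the spectral subspace where $|G^2-\lambda^2|>1$ we have $|G-\lambda|\ge1/(2\lambda+1)$. On its complement, Theorem~\ref{t:free}(ii) applies with $w=2$. Therefore
\[
 \norm{z_+}\le C\big(\norm{z_+}_S+(1+\lambda)\norm{(G-\lambda)z_+}\big)\le C(1+\lambda)r .
\]
Altogether $\norm{\mathbf v}\le C(1+\lambda)(\norm F+\norm F^{1/2}\norm{\mathbf v}^{1/2})$, which implies \eqref{apriori}.
\end{proof}

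\section{A background potential without observability}\label{s:counter}

Theorem~\ref{t:ucp} holds for every bounded potential, so one may ask whether Theorem~\ref{t:per} does too. For $d\ge3$ it does not, even if the observation set is periodic.

\begin{thm}\label{t:counter}
Let $d\ge3$ and $S:=S_{1/2}(5\ZZ^d)$. There exist $c>0$ and a real potential $V\in C^\infty(\RR^d)$, bounded together with each of its derivatives, with the following property. For every sufficiently large $E\in\NN$ there is a normalised $\psi_E\in C_c^\infty(\RR^d)$ such that
\[
 \norm{(-\Delta+V-E)\psi_E}+\norm{\psi_E}_S\le e^{-c\sqrt E}.
\]
\end{thm}

\begin{rem}
Put $H:=-\Delta+V$. The theorem rules out \eqref{res}, so $H$ is not observable from $S$ in any time. For any fixed $w>0$, the function $f:=\chi_{[E-w,E+w]}(H)\psi_E$ satisfies $\norm f\to1$ as $E\to\infty$, and $\norm f_S\le(1+1/w)e^{-c\sqrt E}$. Thus the dependence on $\mu$ in Theorem~\ref{t:ucp} is optimal even on short energy intervals.
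\end{rem}

The construction passes through a chain of modes with increasing angular momentum. Gluing modes in this way is the method of Pli\'s \cite{Pl} and Meshkov \cite{Me}. For the time-dependent equation with complex potentials, related failures of unique continuation go back to Lascar and Zuily \cite{LZ}. Here the potential has to be real, and it has to remain bounded as $E\to\infty$.

We use cylindrical coordinates $(\rho,\varphi,z)$ in $\RR^3$. Let $n_0$ be a large integer. For $n\ge n_0$ put
\[
 m_n:=2^n,\qquad\rho_n:=1+1/n,\qquad Z_n:=[\rho_n-m_n^{-2},\rho_n+m_n^{-2}].
\]
With the Bessel function $J_m$ and the modified Bessel function $I_0$, define
\begin{align*}
 \ell_n&:=m_n,&\omega_n&:=m_n^2/\rho_n^2,&f_n(\rho)&:=J_{m_n}(m_n\rho/\rho_n)&&\text{for }n>n_0,\\
 \ell_n&:=0,&\omega_n&:=-m_n^2,&f_n(\rho)&:=e^{-m_n\rho_n}I_0(m_n\rho)&&\text{for }n=n_0 .
\end{align*}
Given $E\ge2m_{n_0+1}^2$, let $N$ be the largest integer with $2m_N^2\le E$. For $n_0\le n\le N$ set
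\[
 u_n:=\alpha_nf_n(\rho)e^{i\phi_n},\qquad\phi_n:=\ell_n\varphi+z\sqrt{E-\omega_n},
\]
where $\alpha_{n_0}:=1$ and $\alpha_n:=\exp(-2^{n/2})\,\alpha_{n-1}$. Each $u_n$ solves $-\Delta u_n=Eu_n$ in $\RR^3$. We will use Kapteyn's inequality \cite[\S8.7]{Wa}, which implies
\begin{equation}\label{kap}
 |J_m(mx)|\le e^{-m(1-x^2)^{3/2}/3},\qquad0\le x\le1 .
\end{equation}

On $Z_n$, the mode $u_n$ is much larger than both of its neighbours. The next lemma, proved in Appendix~\ref{a:glue}, allows us to switch a neighbour on or off there.

\begin{lem}\label{l:glue}
If $n_0$ is large enough, the following holds for all $E$ as above. Let $n$ and $n'=n\pm1$ lie in $[n_0,N]$, and let $Z$ be one of the two halves of $Z_n$. Then there is a smooth function $v$ on $\{\rho\in Z\}$ with $0<|v|\le2|u_n|$, which equals $u_n$ near $\rho=\rho_n$ and $u_n+u_{n'}$ near the other end of $Z$, and for which $E+\Delta v/v$ is real. This potential and each of its derivatives are bounded uniformly in $n$ and $E$.
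\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Fix $n_0$ as in Lemma~\ref{l:glue}. We first define a function $v_E$ on $\RR^3$.

Between $Z_{n+1}$ and $Z_n$, where $n_0\le n<N$, let $v_E:=u_n+u_{n+1}$. On the inner half of $Z_n$, $n_0\le n<N$, use Lemma~\ref{l:glue} with $n'=n+1$. On the outer half of $Z_n$, $n_0<n\le N$, use it with $n'=n-1$. For $\rho\le\rho_N$ let $v_E:=u_N$. For $\rho\ge\rho_{n_0}$ let $v_E:=F(\rho)e^{i\phi_{n_0}}$. Here $F$ is a fixed positive smooth function which equals $f_{n_0}$ near $\rho_{n_0}$ and $1$ for $\rho\ge2$.

Then $v_E$ is smooth and solves $(-\Delta+V_E)v_E=Ev_E$ with a real potential $V_E$. This potential is given by Lemma~\ref{l:glue} in the gluing zones, equals $\omega_{n_0}+\Delta F/F$ for $\rho\ge\rho_{n_0}$, and vanishes elsewhere. The functions $v_E$, $V_E$ and each derivative of $V_E$ are bounded uniformly in $E$. Since $m_N^2>E/8$, inequality \eqref{kap} gives
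\begin{equation}\label{small}
 |v_E|\le e^{-c_1\sqrt E}\qquad\text{for }\rho\le1/2,
\end{equation}
with a constant $c_1>0$.

For $\rho\ge2$, both $v_E$ and $V_E$ depend only on $z$, and $|v_E|=1$. So we may repeat the construction around every axis $\{j\}\times\RR$ with $j\in5\ZZ^2$. For $d>3$ we let the functions be constant in the remaining variables. Now \eqref{small} holds on all of $S$, and $|v_E|=1$ on a periodic set of positive measure.

Put $L_E:=e^{\sqrt E}$, and choose points $x_E\in5\ZZ^d$ such that the cubes $\Lambda_{2L_E}(x_E)$, $E\in\NN$, are disjoint. Let $V$ equal $V_E$ on $\Lambda_{L_E}(x_E)$, cut it off smoothly within $\Lambda_{2L_E}(x_E)$, and let it vanish elsewhere. Fix $0\ne\zeta\in C_c^\infty(\Lambda_1)$ and put
\[
 \psi:=\zeta\big((x-x_E)/L_E\big)\,v_E .
\]
For large $E$ we have $\norm\psi\ge c_2L_E^{d/2}$ and $\norm\psi_S\le Ce^{-c_1\sqrt E}L_E^{d/2}$. By Caccioppoli's inequality, the $\mathrm L^2$-norm of $\nabla v_E$ on a unit cube is at most $C\sqrt E$. Hence $\norm{(-\Delta+V-E)\psi}\le C\sqrt E\,L_E^{d/2-1}$. The function $\psi_E:=\psi/\norm\psi$ has the required property.
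\end{proof}

\appendix

\section{Gluing with a real potential}\label{a:glue}

Here we prove Lemma~\ref{l:glue}. We consider functions on $Z_n$ or on $Z_n\times(\RR/2\pi\ZZ)$ which depend on the parameters $n_0$, $n$ and $E$. Such a function is called \emph{tame} if, for every $k$, its $C^k$-norm is at most $m_n^{C_k}$. It is called \emph{negligible} if, for all $k$ and $l$, its $C^k$-norm is at most $C_{k,l}m_n^{-l}$. All constants are independent of the parameters. The product of a tame and a negligible function is negligible.

\begin{proof}[Proof of Lemma~\ref{l:glue}]
\emph{Step 1: the amplitudes.} We use the following standard facts \cite{Wa}:
\begin{gather*}
 |J_m^{(k)}|\le1,\qquad2J_m'=J_{m-1}-J_{m+1},\qquad J_m(m)\asymp m^{-1/3},\\
 |I_0^{(k)}(x)|\le e^x\quad(x\ge0),\qquad I_0(x)\asymp x^{-1/2}e^x\quad(x\ge1).
\end{gather*}
They show that $f_n$ and $f_{n+1}$ are tame on $Z_n$, and that $f_n\ge1/m_n$ there. So $1/f_n$ is tame as well.

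On $Z_n$ we have $\rho/\rho_{n-1}\le1-n^{-2}/2$. The recursion and \eqref{kap} therefore bound the $k$th derivative of $f_{n-1}$ by $C_km_n^k\exp(-c\,2^nn^{-3})$ there. For $n-1=n_0$, the same bound follows from the estimate for $I_0^{(k)}$. By the choice of the $\alpha_n$, the function
\[
 \varepsilon(\rho):=\frac{\alpha_{n'}f_{n'}(\rho)}{\alpha_nf_n(\rho)}
\]
is thus negligible, both for $n'=n+1$ and for $n'=n-1$.

\emph{Step 2: the phases.} Let $\psi:=\phi_{n'}-\phi_n$, which is defined modulo $2\pi$. The quantities
\[
 g:=|\nabla\psi|^2,\qquad\gamma:=\nabla\phi_n\cdot\nabla\psi,\qquad
 Q_j:=|\nabla\phi_j|^2-E=\ell_j^2\rho^{-2}-\omega_j
\]
depend only on $\rho$, and $2\gamma=Q_{n'}-Q_n-g$. Since $|\partial_z\psi|\le|\omega_n-\omega_{n'}|$, the functions $g$ and $\gamma$ are tame. In particular, their bounds do not depend on $E$.

We claim that $\gamma\le-1$ on $Z_n$. We have $g\ge\frac45(\ell_n-\ell_{n'})^2\ge m_n^2/5$. For $j\in\{n,n'\}$ with $j>n_0$ we have $Q_j=O(m_n^2n^{-2})$. This proves the claim if $n,n'>n_0$. If $n=n_0$, then $Q_n>0$, which only decreases $\gamma$. If $n'=n_0$, then $Q_{n'}=m_n^2/4$ and $g\ge\frac45m_n^2$, and the claim holds again. Consequently $1/\gamma$ is tame.

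\emph{Step 3: the continuity equation.} Choose a tame cut-off $\zeta(\rho)$ which equals $0$ on the third of $Z$ next to $\rho_n$ and $1$ on the opposite third. Write
\[
 1+\zeta(\rho)\varepsilon(\rho)e^{i\psi}=b(\rho,\psi)\,e^{i\sigma(\rho,\psi)},
\]
where $b-1$ and $\sigma$ are real and negligible, and $\sigma$ is odd in $\psi$. We look for $v$ in the form
\[
 v=\alpha_nA(\rho,\psi)\,e^{i(\phi_n+\sigma)},\qquad A>0 .
\]
The quotient $\Delta v/v$ is real if and only if $\operatorname{div}\big(A^2\nabla(\phi_n+\sigma)\big)=0$. Introduce
\[
 j:=\rho A^2(\gamma+g\,\partial_\psi\sigma),\qquad
 \beta:=\frac{\partial_\rho\sigma}{\gamma+g\,\partial_\psi\sigma}.
\]
Then this condition becomes the transport equation
\begin{equation}\label{transport}
 \partial_\psi j+\partial_\rho(\beta j)=0 .
\end{equation}
Its coefficient $\beta$ is negligible, $2\pi$-periodic in $\psi$ and odd in $\psi$.

Let $j^0:=\rho f_n^2b^2(\gamma+g\,\partial_\psi\sigma)$, which corresponds to $A=f_nb$. On the two outer thirds of $Z$, this choice of $A$ gives $v=u_n$ and $v=u_n+u_{n'}$, respectively. So $j^0$ solves \eqref{transport} there.

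Let $Z'$ be $Z$ with a tenth removed at each end. We solve \eqref{transport} for $\rho\in Z'$ with the initial value $j(\cdot,0)=j^0(\cdot,0)$. The characteristics satisfy
\[
 \partial_\psi X(r,\psi)=\beta\big(X(r,\psi),\psi\big),\qquad X(r,0)=r .
\]
For $|\psi|\le\pi$ the displacement $X-r$ is negligible. Hence, for large $n_0$, all characteristics which meet $Z'$ stay in $Z$. Since $\beta$ is odd, $X$ is even in $\psi$. In particular $X(r,-\pi)=X(r,\pi)$, so $X$ is $2\pi$-periodic. The formula
\[
 j\big(X(r,\psi),\psi\big):=\frac{j^0(r,0)}{\partial_rX(r,\psi)}
\]
therefore defines a smooth periodic solution of \eqref{transport}. By uniqueness it agrees with $j^0$ near both ends of $Z'$, and we extend it by $j^0$ to the rest of $Z$.

\emph{Step 4: the potential.} The function $\rho f_n^2\gamma$ is tame, and $j^0-\rho f_n^2\gamma$ and $X-r$ are negligible. Hence $j-\rho f_n^2\gamma$ is negligible. Thus $j$ determines a positive function $A$ for which $A/f_n-1$ is negligible. The corresponding $v$ has the required values near the ends of $Z$, and $0<|v|\le2|u_n|$.

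Using $E-|\nabla\phi_n|^2+\Delta f_n/f_n=0$, we obtain
\[
 E+\frac{\Delta v}v=\frac{\Delta A}A-\frac{\Delta f_n}{f_n}
 -2\gamma\,\partial_\psi\sigma-g(\partial_\psi\sigma)^2-(\partial_\rho\sigma)^2,
\]
where $\Delta A=\partial_\rho^2A+\rho^{-1}\partial_\rho A+g\,\partial_\psi^2A$. The right-hand side is a real, negligible function of $(\rho,\psi)$. Finally, the derivatives of $\psi$ with respect to $x\in\RR^3$ are bounded by powers of $m_n$, independently of $E$. This gives the asserted bounds on the potential.
\end{proof}

\begin{thebibliography}{WWZZ}
\frenchspacing

\bibitem[AM]{AM} Anantharaman, N., Maci\`a, F.:
Semiclassical measures for the Schr\"odinger equation on the torus,
\emph{J. Eur. Math. Soc.} 16, 1253--1288 (2014).

\bibitem[BT]{BT} Borichev, A., Tomilov, Y.:
Optimal polynomial decay of functions and operator semigroups,
\emph{Math. Ann.} 347, 455--478 (2010).

\bibitem[BuJ]{BJ} Burq, N., Joly, R.:
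Exponential decay for the damped wave equation in unbounded domains,
\emph{Commun. Contemp. Math.} 18, 1650012 (2016).

\bibitem[BuZ]{BZ} Burq, N., Zhu, H.:
Observability of Schr\"odinger propagators on tori in rough settings,
preprint (2025).

\bibitem[EV]{EV} Egidi, M., Veseli\'c, I.:
Scale-free unique continuation estimates and Logvinenko--Sereda theorems on the torus,
\emph{Ann. Henri Poincar\'e} 21, 3757--3790 (2020).

\bibitem[GJM]{GJM} Green, W., Jaye, B., Mitkovski, M.:
Uncertainty principles associated to sets satisfying the geometric control condition,
\emph{J. Geom. Anal.} 32, 80 (2022).

\bibitem[GK]{GK} Green, W., Kleinhenz, P.:
Observability of Schr\"odinger equations in Euclidean space,
preprint (2026).

\bibitem[HWW]{HWW} Huang, S., Wang, G., Wang, M.:
Observable sets, potentials and Schr\"odinger equations,
\emph{Commun. Math. Phys.} 395, 1297--1343 (2022).

\bibitem[J]{J} Jaffard, S.:
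Contr\^ole interne exact des vibrations d'une plaque rectangulaire,
\emph{Portugal. Math.} 47, 423--429 (1990).

\bibitem[K]{Ko} Komornik, V.:
On the exact internal controllability of a Petrowsky system,
\emph{J. Math. Pures Appl.} 71, 331--342 (1992).

\bibitem[LZ]{LZ} Lascar, R., Zuily, C.:
Unicit\'e et non unicit\'e du probl\`eme de Cauchy pour une classe d'op\'erateurs diff\'erentiels \`a caract\'eristiques doubles,
\emph{Duke Math. J.} 49, 137--162 (1982).

\bibitem[LeM]{LM} Le Balc'h, K., Martin, J.:
Observability estimates for the Schr\"odinger equation in the plane with periodic bounded potentials from measurable sets,
preprint (2023).

\bibitem[MP]{MP} Martin, J., Pravda-Starov, K.:
Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations,
\emph{J. Evol. Equ.} 21, 1059--1087 (2021).

\bibitem[Me]{Me} Meshkov, V. Z.:
On the possible rate of decay at infinity of solutions of second order partial differential equations,
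\emph{Math. USSR Sb.} 72, 343--361 (1992).

\bibitem[Mi]{Mi} Miller, L.:
How violent are fast controls for Schr\"odinger and plate vibrations?,
\emph{Arch. Ration. Mech. Anal.} 172, 429--456 (2004).

\bibitem[M\"uR]{MRM} M\"uller, P., Rojas-Molina, C.:
Localisation for Delone operators via Bernoulli randomisation,
\emph{J. Anal. Math.} 147 (2022), arXiv:2003.06325.

\bibitem[NTTV]{NTTV} Naki\'c, I., T\"aufer, M., Tautenhahn, M., Veseli\'c, I.:
Unique continuation and lifting of spectral band edges of Schr\"odinger operators on unbounded domains (with an appendix by A. Seelmann),
\emph{J. Spectr. Theory} 10, 843--885 (2020).

\bibitem[P]{Pl} Pli\'s, A.:
A smooth linear elliptic differential equation without any solution in a sphere,
\emph{Comm. Pure Appl. Math.} 14, 599--617 (1961).

\bibitem[RV]{RMV} Rojas-Molina, C., Veseli\'c, I.:
Scale-free unique continuation estimates and applications to random Schr\"odinger operators,
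\emph{Commun. Math. Phys.} 320, 245--274 (2013).

\bibitem[T]{T} T\"aufer, M.:
Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition,
\emph{ESAIM Control Optim. Calc. Var.} 29, 59 (2023).

\bibitem[WWZZ]{WWZZ} Wang, G., Wang, M., Zhang, C., Zhang, Y.:
Observable set, observability, interpolation inequality and spectral inequality for the heat equation in $\RR^n$,
\emph{J. Math. Pures Appl.} 126, 144--194 (2019).

\bibitem[Wa]{Wa} Watson, G. N.:
\emph{A treatise on the theory of Bessel functions}, 2nd ed.,
Cambridge University Press, Cambridge, 1944.

\bibitem[Wu]{Wu} Wunsch, J.:
Periodic damping gives polynomial energy decay,
\emph{Math. Res. Lett.} 24, 571--580 (2017).

\end{thebibliography}
\end{document}
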